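# Proving the Superfluid to Mott Insulator Transition by Adding a Single Atom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Site-resolved images of bosons in optical lattices are interpreted through a quantum phase transition of the Bose-Hubbard model, whose condensed side has lacked a proof. We prove that the ground state on the square lattice is Bose condensed in the thermodynamic limit, at every filling, for sufficiently weak fixed repulsion. With one or more atoms per site, $U/J\le 1/2$ suffices. Together with the known stability of the insulator, this establishes the transition at every integer filling. The two phases also differ sharply in their number statistics: the structure factor is at least linear in momentum in one and at most quadratic in the other. The proof rests on an infrared bound for the position of one added atom and does not use reflection positivity.

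---

The fate of one particle can expose the order of a whole system. For example, localization of a polymer in a random medium is diagnosed by the overlap of two copies of its path [1], and the rigidity of a point pattern by whether a missing point can be noticed [2]. For lattice bosons, Bakr *et al.* [3] followed the on-site atom number parity of a two-dimensional gas from the superfluid into the Mott insulator (see also [4]). Such data come from finite clouds. That they reflect a phase transition of the infinite Bose-Hubbard model rests on field theory [5] and on Monte Carlo calculations, which place it at $U/J=16.7$ for unit filling [6].

Rigorous results have covered only part of this picture. The insulator is controlled by convergent perturbation theory [7]. Condensation was proved by reflection positivity for hard-core bosons at half filling [8], where a staggered potential can drive a transition [9]. For soft-core bosons, the transition was recently established in the Gutzwiller mean-field functional, in work that describes the transition of the full model as expected but unproved [10]. Recent preprints also obtain condensation in the dilute three-dimensional continuum gas, through second-moment estimates on particle trajectories [11]. Here we treat the two-dimensional soft-core model itself, including the integer fillings of Ref. [3]. To our knowledge this is the first proof of its condensed phase, and hence of its transition.

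We start with $N$ bosons on the periodic lattice $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $V=L^d$ sites and filling $\rho=N/V$. The Hamiltonian is

$$H_N=\sum_i h_i+W,\qquad W=U\sum_{i<j}\delta_{x_i,x_j},\qquad U>0 .$$

The hopping operator $h$ is $-J$ times the lattice Laplacian, with $J>0$ and dispersion $\varepsilon_k=2J\sum_{m=1}^d(1-\cos k_m)$. By the Perron-Frobenius theorem, the normalized ground state $\psi$ on $\ell^2(\Lambda^N)$ is unique and positive, hence symmetric and translation invariant. Its energy is $E_N$, and $N_k$ is the mean occupation of momentum $k$. Number fluctuations are described by the structure factor

$$S(k)=\frac1N\Big\langle\Big|\sum_x n_xe^{ik\cdot x}\Big|^2\Big\rangle,\qquad k\ne0 .$$

**Theorem.**

**(a)** *Let $d=2$, $\rho\ge1$ and $U/J\le\max(1/2,\rho/30)$. For all $L$ above an absolute constant,*

$$N_0\ge\frac N{60},\qquad S(k)\ge\frac{1}{56\,\big(1+2\sqrt{U\rho/\varepsilon_k}\,\big)}-\frac1N .$$

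**(b)** *Let $d=3$ and $U/J\le3.95$. At every positive limiting filling, $\liminf_{L\to\infty}N_0/N>0$.*

**(c)** *Let $d\ge2$. At every positive limiting filling, $\lim_{U/J\to0}\liminf_{L\to\infty}N_0/N=1$.*

**(d)** *Let $d=2$, let $\rho$ be a positive integer, and let $U/J$ be sufficiently large. Then $N_0\le C$ and $S(k)\le C\varepsilon_k/J$, with $C$ independent of $L$ and $k$.*

Parts (a) to (c) are the new results. Part (d) is a short consequence of Ref. [7]. By (a) and (d), the condensate fraction at each integer filling is positive on one interval of $U/J$ and identically zero on another.

The proof uses a thought experiment. Take a snapshot of $\psi$, add one atom on a uniformly random site, and shuffle the labels. Can an observer tell which atom was added? For $X=(x_0,\dots,x_N)$, define

$$f_i(X)=\frac{\psi(X\text{ without }x_i)}{\sqrt{(N+1)V}},\qquad r=\Big(\sum_if_i^2\Big)^{1/2},\qquad a_i=\frac{f_i}{r},\qquad p_i=a_i^2 .$$

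The modified snapshot has distribution $r^2$, whose average we write as $\mathbb E$. Given $X$, atom $i$ is the added one with probability $p_i$. Two independent guesses drawn from $p$ agree with probability

$$q=\mathbb E\sum_ip_i^2 .$$

In the atomic limit of a Mott insulator the overfilled site is obvious, and $q=1/(\rho+1)$. In the ideal gas, $q=1/(N+1)$.

Small $q$ forces condensation. Creating an atom of momentum $k$ in $\psi$ gives the wavefunction $\sum_ie^{ik\cdot x_i}f_i$, so

$$N_k+1=\mathbb E\Big|\sum_ie^{ik\cdot x_i}a_i\Big|^2 .\tag{1}$$

Since $\sum_ia_i^2=1$, Hölder's inequality gives $(\sum_ia_i)^2\sum_ia_i^4\ge1$. Jensen's inequality then yields

$$N_0+1\ge1/q .\tag{2}$$

Next we resolve the two guesses in space. Let

$$G(x)=\mathbb E\sum_{i\ne j}p_ip_j\,\delta_{x_i-x_j,x},\qquad D=G(0),\qquad \sigma_k=\mathbb E\Big|\sum_ip_ie^{ik\cdot x_i}\Big|^2 .$$

The Fourier transform of $G$ is $\sigma_k-q$, and $\sigma_0=1$. Choose any $\mu$ with $0<\mu\le E_N-E_{N-1}$, and set $B=2UD-\mu q$. Our central estimate, valid at every coupling and filling, is

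$$B\ge0,\qquad \sigma_k\le q+4\sqrt{Bq/\varepsilon_k}\quad(k\ne0).\tag{3}$$

It is derived in the Methods by using $r$ as a trial state with one more atom and $f_if_j/r$ as a trial state with one fewer. The extensive energies drop out because $E_N$ is convex in $N$, which we also prove.

The first inequality in (3), and maximization of $Bq$ over $q$, give

$$q\le 2UD/\mu,\qquad Bq\le U^2D^2/\mu .\tag{4}$$

As in the classical infrared method [8,12], we now sum over momenta:

$$D\le\frac1V+\frac{4UI_\infty}{\sqrt\mu}\,D,\qquad I_\infty=\frac1V\sum_{k\ne0}\varepsilon_k^{-1/2}.\tag{5}$$

The sum $I_\infty$ stays bounded exactly when $d\ge2$. At weak coupling $\mu$ can be taken of order $U\rho$, so the coefficient of $D$ on the right is of order $\sqrt{U/(\rho J)}$. Once it is below one, $D$ and $q$ are $O(1/V)$, and (2) gives a macroscopic condensate.

The theorem also locates the difference between the phases in the statistics that a microscope records. Let $L\to\infty$ first, and integrate $S(k)$ against the squared Fourier transform of an $\ell\times\ell$ window. The atom number variance in the window is at least of order $\ell\ln\ell$ in regime (a), and at most of order $\ell$ in regime (d). Such a logarithm is expected from phonon theory [13]; here the lower bound follows from the Hamiltonian. Measuring it requires number-resolved imaging [14] rather than parity alone.

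Bakr *et al.* asked whether the double-well picture of adiabaticity, with a gap of order $U$, extends to a lattice. In regime (a), Feynman's variational argument [15] gives an excitation of energy at most $\varepsilon_k/S(k)$. At fixed $U$, $J$ and $\rho$, the gap therefore closes at least as fast as $1/L$. This excludes a size-independent gap along ramps that start in that regime. It does not determine the local relaxation time that they measured.

Our results concern homogeneous ground states, and the superfluid is identified by its condensate rather than by its stiffness. The proved range at unit filling lies well below the numerical critical value, and we do not show that there is only one critical point. Narrowing this interval is a natural next step. Because (3) holds at all couplings, sharper information on $G$ at short distances could be used directly for that purpose.

## Materials and Methods

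We set $J=1$ and take $L\ge3$ and $N\ge2$.

### Convexity of the ground-state energy

**Lemma.** *On any finite connected graph, with $h$ the positive graph Laplacian and $U\ge0$, one has $E_{n+1}+E_{n-1}\ge2E_n$ for all $n\ge1$.*

Call a polynomial *stable* if it has no zero with all variables in the open upper half-plane. We propagate stability along a semigroup, as was done for the exclusion process in Ref. [16]. Two published facts are needed.

1. A linear map $\mathcal T$ on polynomials of degree at most $M$ in each variable $y_x$ sends stable polynomials to stable polynomials or zero, provided $\mathcal T[\prod_x(y_x+u_x)^M]$ is stable in $(y,u)$ [17].
2. For $0<\theta\le1$, multiplying the coefficient of $y^n$ by $\theta^{n^2}$ preserves real-rootedness (Laguerre; see [18]).

*Proof.* Identify a symmetric $n$-atom function $g$ with the polynomial $\sum_Xg(X)\,y_{x_1}\cdots y_{x_n}$.

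Hopping for an imaginary time $s$ acts by the substitution $y\mapsto e^{-sh}y$. This matrix has nonnegative entries and unit row sums, so the substitution preserves stability.

The operator $e^{-sW}$ multiplies $\prod_xy_x^{n_x}$ by $\prod_x\theta^{n_x(n_x-1)}$, with $\theta=e^{-sU/2}$. By fact 2, the polynomial $\sum_n\binom Mn\theta^{n(n-1)}y^n$ has only negative zeros. Its homogenization is thus a product of factors $y+cu$ with $c>0$, up to a constant, and is stable. By fact 1, $e^{-sW}$ preserves stability.

Now evolve the stable polynomial $(1+\sum_xy_x)^M$ for an imaginary time $\tau$. Its constant term stays equal to one, so the Trotter formula and Hurwitz's theorem show that it stays stable. Setting all $y_x=y$ gives the real-rooted polynomial

$$\sum_n\binom MnZ_n\,y^n,\qquad Z_n=\langle1,e^{-\tau H_n}1\rangle .$$

Newton's inequalities give $Z_n^2\ge Z_{n-1}Z_{n+1}$ for $n<M$. The ground states are positive, so $-\tau^{-1}\ln Z_n\to E_n$ as $\tau\to\infty$. Since $M$ is arbitrary, the lemma follows. ∎

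### Energy balance for two guesses

Write $H=H_{N+1}$ and $w_i=U\sum_{j\ne i}\delta_{x_i,x_j}$. Let $H^{(i)}$ and $H^{(ij)}$ be the Hamiltonians with the indicated atoms omitted. Because $f_i$ does not depend on $x_i$,

$$Hf_i=(E_N+w_i)f_i .\tag{6}$$

Let $X'$ range over the configurations reached from $X$ by one hop. Primes denote values at $X'$, and $\nabla g=g'-g$. For functions on ordered pairs $(X,X')$, define

$$(A_1,A_2)=\tfrac12\sum_{X,X'}rr'\,\overline{A_1}A_2,\qquad \|A\|^2=(A,A).$$

For any real function $g$, direct expansion gives

$$H(rg)=g\,Hr-\sum_{X'}r'\nabla g,\qquad \langle rg,H(rg)\rangle=\sum_Xg^2\,r\,Hr+\|\nabla g\|^2 .\tag{7}$$

Set $\Phi_{ij}=ra_ia_j=f_if_j/r$. Insert $\nabla(a_ia_j)=a_i\nabla a_j+a_j\nabla a_i+\nabla a_i\nabla a_j$ into (7) and use (6). This gives the exact identity

$$(H-w_i-w_j)\Phi_{ij}=\Big(2E_N-\frac{Hr}{r}\Big)\Phi_{ij}-\sum_{X'}r'\,\nabla a_i\,\nabla a_j .\tag{8}$$

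Fix a momentum $k\neq0$ and a number $0\le t<1$. Abbreviate $\varepsilon=\varepsilon_k$ and $\sigma=\sigma_k$, and put

$$z_i=e^{ik\cdot x_i},\qquad P=\sum_ip_iz_i,\qquad K_{ij}=1+t\,\mathrm{Re}(z_i\bar z_j),\qquad \chi=\sqrt{1+t|P|^2}.$$

Then $K_{ij}\ge1-t$, $\ \sum_{ij}K_{ij}\Phi_{ij}^2=r^2\chi^2$, and $\mathbb E\chi^2=1+t\sigma$. We bound

$$Q=\sum_{i,j}\big\langle K_{ij}\Phi_{ij},(H-w_i-w_j)\Phi_{ij}\big\rangle$$

from both sides.

*Upper bound.* Let $\Gamma(X,X')=\sum_iz_ia_i\nabla a_i$. The last term of (8) contributes $-2\|\sum_ia_i\nabla a_i\|^2-2t\|\Gamma\|^2$ to $Q$. By (7) and the variational principle,

$$\sum_X\chi^2\,r\,Hr\ge E_{N+1}(1+t\sigma)-\|\nabla\chi\|^2 .$$

Since $|P|\le1$, we also have $|\nabla\chi|^2\le t^2|\nabla P|^2/(1+t)$.

Let $l$ be the atom that hops between $X$ and $X'$, and put $\eta=a_la_l'\nabla z_l$. Expanding the definitions gives

$$\Gamma(X,X')-\Gamma(X',X)=\nabla P-\eta .$$

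The two terms on the left have equal norm, so $\|\nabla P-\eta\|\le2\|\Gamma\|$. Hence

$$Q\le(2E_N-E_{N+1})(1+t\sigma)+\frac{t^2}{1+t}\|\nabla P\|^2-\frac t2\|\nabla P-\eta\|^2 .\tag{9}$$

*Lower bound.* The operators in $Q$ decompose as

$$H-w_i-w_j=h_i+h_j+H^{(ij)}-U\delta_{x_i,x_j}\quad(i\ne j),\qquad H-2w_i=h_i+H^{(i)}-w_i .$$

The weight $K_{ij}$ is positive and depends only on $x_i$ and $x_j$, and $K_{ii}=1+t$. We may therefore use $H^{(ij)}\ge E_{N-1}$ and $H^{(i)}\ge E_N$ at fixed $x_i,x_j$. These terms contribute at least

$$E_{N-1}(1+t\sigma)+(1+t)\mu q .$$

The terms $-U\delta_{x_i,x_j}$ contribute $-(1+t)UD$. So do the terms $-w_i$, because $p_i=p_j$ whenever $x_i=x_j$.

For the hopping terms, define the nonnegative quantities

$$T=\sum_{i\ne j}\langle\Phi_{ij},(h_i+h_j)\Phi_{ij}\rangle,\qquad T_1=\sum_i\langle\Phi_{ii},h_i\Phi_{ii}\rangle=\tfrac12\sum_{X,X'}f_l^2(\nabla a_l)^2 .$$

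The terms with $i=j$ contribute $(1+t)T_1$. For $i\ne j$, use

$$\Phi\,h_i\Phi=\tfrac12\sum_{\text{hops of }i}(\nabla\Phi)^2+\tfrac12h_i(\Phi^2),\qquad h_iK_{ij}=t\varepsilon\,\mathrm{Re}(z_i\bar z_j),$$

and the same relations for $h_j$. These terms contribute at least $(1-t)T+t\varepsilon(\sigma-q)$.

Comparing with (9) and applying the lemma, we obtain

$$(1-t)T+(1+t)T_1+t\varepsilon(\sigma-q)+\frac t2\|\nabla P-\eta\|^2-\frac{t^2}{1+t}\|\nabla P\|^2\le(1+t)B .\tag{10}$$

At $t=0$ this gives

$$0\le T\le B\le2UD .\tag{11}$$

### The infrared bound

When atom $l$ hops, $f_l$ is unchanged, so $rr'a_la_l'=f_l^2$. Summation by parts in $x_l$ gives

$$(\eta,\nabla P)=\tfrac12\sum_{X,X'}f_l^2\,\overline{\nabla z_l}\,\nabla P=\varepsilon\sum_X\sum_lf_l^2\,\bar z_lP=\varepsilon\sigma .\tag{12}$$

Similarly, $\|\eta\|^2=\frac12\sum_{X,X'}f_l^2\,a_la_l'\,|\nabla z_l|^2$. Write $a_la_l'=\frac12(p_l+p_l')-\frac12(\nabla a_l)^2$. The first part contributes exactly $\varepsilon q$, and $|\nabla z_l|^2\le4$ controls the second. Thus

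$$\varepsilon q-2T_1\le\|\eta\|^2\le\varepsilon q .\tag{13}$$

Expand $\|\nabla P-\eta\|^2$ in (10) using (12) and the lower bound in (13). The terms $t\varepsilon\sigma$ cancel. The coefficients of $T$ and $T_1$ remain positive, so we may drop both terms, leaving

$$\frac{1-t}{1+t}\|\nabla P\|^2\le\varepsilon q+\frac{2(1+t)}{t}B .$$

On the other hand, Cauchy-Schwarz applied to (12), with the upper bound in (13), gives $\|\nabla P\|^2\ge\varepsilon\sigma^2/q$. Set $t=s/(s+2)$ and $y=2\sqrt{Bq/\varepsilon}$. Then for every $s>0$,

$$\sigma^2\le q^2+2y^2+s(q^2+y^2)+y^2/s .$$

The infimum over $s$ is $\big(y+\sqrt{q^2+y^2}\big)^2\le(q+2y)^2$. With (11), this proves (3).

### A sharper condensation criterion

We improve (5) by using (11) at short distances. Moving $x_i$ by a unit vector $u$ maps the configurations with $x_i-x_j=x$ bijectively onto those with $x_i-x_j=x+u$. The triangle inequality in $\ell^2$ therefore gives

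$$\langle\sqrt G,h\sqrt G\rangle\le T/2\le UD .$$

For $\kappa>0$, the function $\nu=\kappa(h+\kappa)^{-1}\delta_0$ is a probability distribution on $\Lambda$. Define

$$R_\kappa=\frac1V\sum_k\frac{\varepsilon_k}{(\varepsilon_k+\kappa)^2},\qquad I_\kappa=\frac1V\sum_{k\ne0}\frac{\kappa}{(\varepsilon_k+\kappa)\sqrt{\varepsilon_k}} .$$

Since $\delta_0-\nu=h(h+\kappa)^{-1}\delta_0$, Cauchy-Schwarz gives

$$\sqrt D-\langle\nu,\sqrt G\rangle\le\sqrt{R_\kappa UD}.$$

The Fourier transform of $\nu$ is positive, so Jensen's inequality, (3) and (4) give

$$\langle\nu,\sqrt G\rangle^2\le\langle\nu,G\rangle\le\frac1V+\frac{4UI_\kappa}{\sqrt\mu}D .$$

Suppose that $UR_\kappa<1$ and

$$\Theta\equiv\big(1-\sqrt{UR_\kappa}\big)^2-\frac{4UI_\kappa}{\sqrt\mu}>0 .$$

The last two estimates then give $D\le1/(\Theta V)$. By (3) and (4),

$$q\le\frac{2U}{\mu\Theta V},\qquad \sigma_k\le\frac{2U}{\mu\Theta V}\Big(1+2\sqrt{\mu/\varepsilon_k}\Big)\quad(k\neq0).\tag{14}$$

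The choice $\kappa=\infty$, with $R_\infty=0$, is allowed and reproduces (5). For $d\ge2$, the sums $R_\kappa$ and $I_\kappa$ converge to their Brillouin-zone integrals as $L\to\infty$.

### Lower bounds on the chemical potential

Let $H_{\rm kin}=\sum_ih_i$. Removing atom $i$ from $H_N$ leaves an operator bounded below by $E_{N-1}$. Taking its expectation in $\psi$ and summing over $i$ gives

$$N(E_N-E_{N-1})\ge\langle H_{\rm kin}+2W\rangle\ge E_N .\tag{15}$$

*The range of part (a).* We claim that $\mu=2U\rho/5$ is admissible. For $\rho\ge5/3$, this follows from $\langle2W\rangle/N\ge U(\rho-1)$.

For $1\le\rho\le5/3$ we have $U\le1/2$. In terms of the site annihilation operators $b_x$, write $H_{\rm kin}+2W$ as the sum over the $2V$ bonds of

$$(b_x-b_y)^\dagger(b_x-b_y)+\tfrac U4\big[n_x(n_x-1)+n_y(n_y-1)\big].$$

This two-site model has ground energy zero with zero or one atom. With two atoms its ground energy is

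$$2+\tfrac U4-\sqrt{4+\tfrac{U^2}{16}}\ \ge\ \tfrac U4-\tfrac{U^2}{64}\ \ge\ 0.24\,U .$$

By the lemma, the bond operator is at least $0.24\,U(n_x+n_y-1)$. Equation (15) gives $E_N-E_{N-1}\ge0.48\,U(2\rho-1)/\rho$. This exceeds $2U\rho/5$, because $(2\rho-1)/\rho^2\ge0.84$ on the interval.

*Arbitrary filling.* Fix $0<\zeta<1$ and a cube $\mathcal C$ of side $\ell<L$ with $v=\ell^d$ sites. For $U\le U_0(\ell,\zeta)$, the energy of $n$ atoms in $\mathcal C$ with free boundaries is at least $(1-\zeta)Un(n-1)/(2v)$, for every $n$. For $n\ge v/\zeta$ this follows from $\sum_xn_x^2\ge n^2/v$. For the finitely many other $n$, it follows from first-order perturbation theory about the nondegenerate constant ground state at $U=0$.

Averaging over translates of $\mathcal C$, and using a constant trial state for the upper bound, we find

$$(1-\zeta)\frac{\langle n_{\mathcal C}(n_{\mathcal C}-1)\rangle}{v^2}\le\frac{2E_N}{UV}\le\rho^2 ,\tag{16}$$

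where $n_{\mathcal C}$ counts the atoms in $\mathcal C$. For $\zeta=1/4$ and $v>3/\rho$, the left side is at least $\rho^2/2$. Since $E_N$ increases with $U$, (15) shows that

$$\mu=\tfrac14\rho\min(U,U_0)\tag{17}$$

is admissible for every $U$, with $U_0$ independent of $L$.

### Evaluation of the constants

In two dimensions, substitute $s_m=2\sin(k_m/2)$ and use $(1-s_1^2/4)(1-s_2^2/4)\ge1-\varepsilon/4$. The density of states for $\varepsilon<4$ is then at most $1/(4\pi\sqrt{1-\varepsilon/4})$. The region $\varepsilon\ge4$ is half of the zone. We also use

$$\int_0^4\Big[\frac1{\sqrt{1-\varepsilon/4}}-1\Big]\frac{d\varepsilon}{\varepsilon}=\ln4,\qquad \int_0^4\frac{d\varepsilon}{(\varepsilon+\kappa)\sqrt{\varepsilon(4-\varepsilon)}}=\frac{\pi}{\sqrt{\kappa(4+\kappa)}} .$$

These give

$$\lim_{L\to\infty}R_\kappa\le\frac1{4\pi}\Big[\ln\Big(4+\frac{16}\kappa\Big)-\frac4{4+\kappa}\Big]+\frac18,\qquad \lim_{L\to\infty}I_\kappa\le\frac12\sqrt{\frac\kappa{4+\kappa}}+\frac{\kappa}{4(4+\kappa)} .$$

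Take $\mu=2U\rho/5$ and $L$ above an absolute constant. For $U\le1/2$, choose $\kappa=1/256$. Then $R_\kappa<0.708$ and $I_\kappa<0.016$, so

$$\Theta\ge(1-\sqrt{0.354})^2-0.064\sqrt{5/4}>0.09 .$$

For $U\le\rho/30$, choose $\kappa=\infty$. Then $I_\infty<0.76$, so $\Theta\ge1-3.04/\sqrt{12}>0.09$.

In both cases (14) gives

$$q\le\frac{56}N,\qquad \sigma_k\le\frac{56}N\Big(1+2\sqrt{U\rho/\varepsilon_k}\Big).\tag{18}$$

By (2), $N_0\ge N/60$ once $N\ge840$. This is the first claim of (a).

In three dimensions, $\lim_{L\to\infty}R_\kappa$ is at most Watson's integral [19],

$$\int\frac{d^3k}{(2\pi)^3}\frac1{\varepsilon_k}=0.25273\ldots<\frac1{3.95}.$$

By dominated convergence, $\lim_{L\to\infty}I_\kappa$ tends to zero as $\kappa\to0$. With $\mu$ from (17) and a small fixed $\kappa$, $\Theta$ therefore has a positive limit whenever $U\le3.95$. Equations (14) and (2) prove (b).

### Complete condensation at weak coupling

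For small $U$, take $\mu=U\rho/4$ and $\kappa=\infty$, so that $\Theta\ge1/2$. Equation (14) becomes

$$\sigma_k\le\frac{16}N\Big(1+\sqrt{U\rho/\varepsilon_k}\Big).$$

For the cube $\mathcal C$, define the random variables

$$\alpha=\frac{V}{v\sqrt N}\sum_{i:\,x_i\in\mathcal C}a_i,\qquad \beta=\frac Vv\sum_{i:\,x_i\in\mathcal C}p_i,\qquad \gamma=\frac{\#\{i:x_i\in\mathcal C\}}{\rho v}.$$

Cauchy-Schwarz gives $0\le\alpha\le\sqrt{\beta\gamma}\le\omega$, where $\omega=(\beta+\gamma)/2$.

Let $\varphi_k=v^{-1}\sum_{x\in\mathcal C}e^{ik\cdot x}$. It obeys $\sum_k|\varphi_k|^2=V/v$ and $1-c_\ell\varepsilon_k\le|\varphi_k|^2\le1$, with $c_\ell$ independent of $L$. Translation invariance gives

$$\mathbb E(\beta-1)^2=\sum_{k\ne0}|\varphi_k|^2\sigma_k\le\frac{16}{\rho v}+16I_\infty\sqrt{U/\rho}.$$

Using (1) and $\sum_k\varepsilon_kN_k\le E_N\le NU\rho/2$, we likewise obtain

$$\mathbb E\alpha^2=\frac1N\sum_k|\varphi_k|^2(N_k+1)\ge1-\tfrac12c_\ell U\rho .$$

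The added atom lies in $\mathcal C$ with probability $v/V$, so (16) gives

$$\limsup_{L\to\infty}\mathbb E(\gamma-1)^2\le\frac\zeta{1-\zeta}+\frac1{\rho v}.$$

Take $L\to\infty$, then $U\to0$, and finally $\ell\to\infty$ with $\zeta=1/\ell$. In this limit $\omega\to1$ in mean square. Since $0\le\mathbb E(\omega-\alpha)^2\le\mathbb E\omega^2-\mathbb E\alpha^2$, it follows that $\mathbb E\alpha\to1$.

By translation invariance and (1),

$$\mathbb E\alpha=N^{-1/2}\,\mathbb E\sum_ia_i\le\sqrt{(N_0+1)/N},$$

and the right side does not depend on $\ell$. This proves (c).

### Number fluctuations and the Mott insulator

Let $k\ne0$ and $F=\sum_je^{ik\cdot x_j}$. The added atom is uniform and independent of the others, so

$$\mathbb E[P\bar F]=1,\qquad \mathbb E|F|^2=NS(k)+1 .$$

Cauchy-Schwarz gives $\sigma_k\,(NS(k)+1)\ge1$. With (18), this completes (a).

In the $N$-atom system, $F\psi$ is orthogonal to $\psi$ and has squared norm $NS(k)$. Moreover,

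$$\langle F\psi,(H_N-E_N)F\psi\rangle=\tfrac12\sum_{X,X'}\psi\psi'\,|\nabla F|^2\le N\varepsilon_k .\tag{19}$$

This is the bound $\varepsilon_k/S(k)$ on the excitation energy used in the main text.

For (d) we use Theorem 1 of Ref. [7], which allows infinite-dimensional sites. It concerns translation-invariant, finite-range Hamiltonians $\sum_x(A_x+Y_x)$ on periodic boxes. Each $A_x$ must be diagonal in a product basis and have, on its support, a unique product ground state of energy zero with gap at least one. The perturbations must satisfy $\pm Y_x\le c_1A_x+c_2$ as quadratic forms. If $c_1$ and $c_2$ are small enough, the ground state is unique, with a gap bounded below independently of $L$.

For integer $\rho$, consider $\mathcal K=H-U(\rho-\frac12)\hat N$, where $H$ now acts on Fock space and $\hat N$ is the atom number. Up to a constant, $6\mathcal K/U$ has the required form. Here $A_x$ is the sum of $(n_y-\rho)^2$ over $x$ and its two forward neighbors, and $Y_x$ is $6/U$ times the sum of $(b_x-b_y)^\dagger(b_x-b_y)$ over the two forward bonds. The inequalities

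$$0\le(b_x-b_y)^\dagger(b_x-b_y)\le2(n_x+n_y),\qquad n\le\rho+(n-\rho)^2$$

give $c_1=24/U$ and $c_2=48\rho/U$. For large $U$, the operator $\mathcal K$ therefore has a gap $\Delta>0$ independent of $L$. Its ground state remains unique as the hopping is turned off, so it contains exactly $\rho V$ atoms and equals $\psi$.

Equation (19) now gives $S(k)\le\varepsilon_k/\Delta$. For the zero-momentum operator $b=V^{-1/2}\sum_xb_x$,

$$\Delta\,(2N_0+1)\le\big\langle[b,[\mathcal K,b^\dagger]]\big\rangle=U(\rho+\tfrac12).$$

Thus $N_0$ is bounded independently of $L$, which proves (d). ∎
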